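\documentclass[11pt]{article}
\usepackage{amssymb,amsfonts,amsmath,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\ent}{Ent}
\DeclareMathOperator{\vol}{Vol}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}

\begin{document}

\title{Waist inequalities, concentration of measure and Stein kernels: isoperimetry in every codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study isoperimetric inequalities of arbitrary codimension, in the form of Gromov's waist inequalities, with constants that do not depend on the dimension. Our main result extends the Kannan--Lov\'asz--Simonovits theorem from hypersurfaces to every codimension. For an isotropic log-concave measure on $\R^n$, any continuous map to $\R^k$ has a fiber whose $r$-neighborhood has measure at least $(cr/\sqrt{k\Lambda})^k$, where $\Lambda=\min\{k,\log(en),n/k\}$ and $r\leq\sqrt{k\Lambda}$. Consequently, flat sections of any convex body are optimal up to a factor depending only on the codimension. For log-concave measures that have a bounded Stein kernel, or are merely sub-Gaussian, we obtain the Gaussian waist inequality up to a universal constant. These results come from a general principle: under log-concavity, concentration of measure implies a waist inequality in every codimension. Without log-concavity, we prove a sharp weighted waist inequality in which the weight is the Stein kernel of the moment map.
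\end{abstract}

\section{Introduction}

Stein kernels have become a useful tool in the study of functional inequalities (\cite{LNP,CFP,Fathi,Saumard}). On the real line, Saumard \cite{Saumard} showed that the Stein kernel is the weight of a Poincar\'e inequality, and that a bounded kernel forces Gaussian concentration and, for a continuous positive density, a positive Cheeger constant. He asked whether the last property survives in higher dimension, and whether there is a weighted isoperimetric inequality built on the kernel (\cite{Saumard}, Section 3.4). Fathi \cite{Fathi} extended the weighted Poincar\'e inequality to $\R^n$ by means of moment maps.

For log-concave measures, the central question in high-dimensional isoperimetry was the conjecture of Kannan, Lov\'asz and Simonovits (KLS) \cite{KLS}. It asserts that hyperplanes solve the isoperimetric problem up to a universal factor. It has just been proved (\cite{BKL,BK}), as has the dimension-free log-Sobolev inequality for sub-Gaussian log-concave measures (\cite{OAI}). These theorems concern hypersurfaces, that is, level sets of real functions.

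In higher codimension, isoperimetry takes the form of a waist inequality. Write $F_r$ for the closed $r$-neighborhood of a set $F$, and $\gamma_n$ for the standard Gaussian measure. Gromov \cite{Gromov} proved that every continuous $f:\R^n\to\R^k$ has a fiber $F=f^{-1}(t)$ such that
\begin{equation}
\gamma_n(F_r)\geq\gamma_k\left(|x|\leq r\right),\qquad r>0. \label{gromov}
\end{equation}
The right-hand side lies between $(cr/\sqrt k)^k$ and $(Cr/\sqrt k)^k$ for $r\leq\sqrt k$. The inequality passes to Lipschitz images of $\gamma_n$, such as strongly log-concave measures and the cube (see \cite{Klartag,AK}). For a general convex body of volume one, Klartag \cite{Klartag} found a position in which some fiber always has $(n-k)$-dimensional volume at least $c^{n-k}$. To our knowledge, no bound independent of $n$ was available for general convex bodies in any codimension $k\geq2$.

We prove such a bound for every $k$. More precisely, set
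\begin{equation}
\Lambda=\min\{k,\ \log(en),\ n/k\}. \label{Lambda}
\end{equation}
If $\mu$ is isotropic and log-concave, every continuous $f:\R^n\to\R^k$ has a fiber $F$ with
\begin{equation}
\mu\big(F_{C\sqrt{k\Lambda}}\big)\geq\frac12
\qquad\text{and}\qquad
\mu(F_r)\geq\left(\frac{cr}{\sqrt{k\Lambda}}\right)^k,\quad 0<r\leq\sqrt{k\Lambda} \label{intro_main}
\end{equation}
(Theorem \ref{th_main}). In particular, half of the mass lies within distance $Ck$ of a single fiber, whatever $n$ is. It follows that in any convex body, in any position, flat sections are optimal up to the factor $(C\Lambda)^{k/2}\leq(Ck)^{k/2}$ (Corollary \ref{cor_bodies}). For $k=1$ this is the KLS theorem, which we use and do not reprove.

If a log-concave measure has a Stein kernel bounded by $\sigma^2$, we obtain (\ref{intro_main}) with $\sigma^2$ in place of $\Lambda$ (Theorem \ref{th_subgauss}). This is (\ref{gromov}) up to a universal rescaling. We do not know whether the factor $\Lambda$ can be removed for all isotropic log-concave measures.

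Both results derive from Theorem \ref{th_conc}, which says that for log-concave measures, concentration at the level $e^{-Ck}$ implies the waist inequality in codimension $k$. This is a counterpart in all codimensions of E.~Milman's theorem that concentration implies isoperimetry under convexity \cite{Milman}. Its proof uses only classical results.

The starting point is Gromov's partition of the space into nearly $k$-dimensional convex cells. Applied to $\mu$ itself, it loses a factor that grows with $n$, because the cells can be long. For instance, given the sum of two independent exponential variables, their difference is uniform on an interval of twice that length, and the largest of $n/2$ such sums is of order $\log n$. We therefore partition a Gaussian noise instead, at a decreasing sequence of scales, and apply the Borsuk--Ulam theorem once to all the scales together. Each change of scale loses a factor $e^{Ck}$ in measure, and concentration recovers this loss before the next one.

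We also address the two questions of \cite{Saumard} for measures that are not log-concave. A bounded Stein kernel does not imply a positive Cheeger constant when $n\geq2$ (Remark \ref{rem_counter}). However, let $d_\tau$ be the distance attached to Fathi's kernel $\tau$. Under a mild regularity assumption, every continuous map to $\R^k$ has a fiber $F$ with
\begin{equation}
\E\left[d_\tau(X,F)^2\right]\leq k, \label{intro_weighted}
\end{equation}
and the constant is sharp (Theorem \ref{th_weighted}).

Section \ref{sec_background} collects the background on Stein kernels and convex partitions. Inequality (\ref{intro_weighted}) is proved in Section \ref{sec_weighted}. Section \ref{sec_waist} contains the results on log-concave measures, and Section \ref{sec_bodies} applies them to convex bodies.

\section{On Stein kernels and convex partitions\label{sec_background}}

Throughout, $1\leq k\leq n$, $\gamma=\gamma_n$, and $c,C$ denote positive universal constants that may change from line to line. We set $A_r=\{x:d(x,A)\leq r\}$ for the Euclidean distance $d$. Unless stated otherwise, a log-concave measure is a probability measure with a log-concave density on $\R^n$. It is isotropic if it is centered with identity covariance.

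A matrix field $\tau$ is a Stein kernel of a centered vector $X\sim\mu$ if
\begin{equation}
\E\langle X,\phi(X)\rangle=\E\langle\tau(X),\nabla\phi(X)\rangle_{HS} \label{stein}
\end{equation}
for all smooth maps $\phi:\R^n\to\R^n$ with bounded derivative. By \cite{CEK}, a centered measure that is not supported in a hyperplane is the image of a probability measure $e^{-\varphi}dx$ under $\nabla\varphi$, for some convex function $\varphi$. We say that $\mu$ is \emph{regular} if $\varphi$ is $C^2$ with positive definite Hessian on an open convex set $\Omega$, is infinite outside $\Omega$, and tends to $+\infty$ at the boundary of $\Omega$. Then $\nabla\varphi$ is a diffeomorphism onto an open set $I(\mu)$, and
\begin{equation}
\tau=\nabla^2\varphi\circ(\nabla\varphi)^{-1} \label{kernel}
\end{equation}
is a Stein kernel of $\mu$ (\cite{Fathi}). On the line, every centered measure with a positive continuous density on an open interval is regular, and (\ref{kernel}) is the kernel studied in \cite{Saumard}.

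We turn to the topological tool. Let $S^k$ be the unit sphere of $\R^{k+1}$ and put $\Theta_h=(S^k)^h$. We define \emph{antipodal trees} $\T\subset\Theta_h$ by induction. The one-point space $\Theta_0$ is an antipodal tree, and those in $\Theta_{h+1}$ are the sets
\[
(\{\theta\}\times\T_+)\cup(\{-\theta\}\times\T_-),
\]
where $\theta\in S^k$ and $\T_\pm$ are antipodal trees in $\Theta_h$. Thus an antipodal tree in $\Theta_{h+h'}$ has the form $\bigcup_{\theta\in\T}\{\theta\}\times\T_\theta$, with antipodal trees $\T\subset\Theta_h$ and $\T_\theta\subset\Theta_{h'}$.

The next lemma is Gromov's Borsuk--Ulam theorem (\cite{Gromov}, see also \cite{Memarian,Klartag}). We recall the proof, since our formulation is slightly different.

\begin{lemma}
\label{lem_BU}Every continuous map $g:\Theta_h\to\R^k$ is constant on some antipodal tree.
\end{lemma}

\begin{proof}
Consider the rooted binary tree of depth $h\geq1$. Let $M$ be the set of labelings of its edges by vectors of $S^k$ such that sibling edges have opposite labels. Let $V$ be the space of such labelings by vectors of $\R^k$. Both have dimension $k(2^h-1)$. The $2^h$ branches of a labeling in $M$ form an antipodal tree.

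The automorphism group $\Gamma$ of the binary tree has order $2^{2^h-1}$ and acts on $M$ and on $V$. The action on $M$ is free, because a nontrivial automorphism exchanges two sibling edges. Forgetting the last coordinate of each label defines an equivariant map $M\to V$. Its zeros are nondegenerate, and there are $2^{2^h-1}$ of them, so they form a single orbit. Hence the bundle $(M\times V)/\Gamma$ over $M/\Gamma$ has a nonzero top Stiefel--Whitney class, and every continuous equivariant map $M\to V$ vanishes somewhere.

Apply this to the map which assigns to an edge the sum of $g$ over the branches through it, minus the same sum for its sibling. At a zero of this map, induction from the leaves shows that $g$ takes the same value on all branches.
\end{proof}

We call \emph{scheme} a continuous map $\xi:\Theta_h\to\R^n$, for some $h\geq0$. Its \emph{outcomes} are the finite sets $\xi(\T)$, where $\T$ is an antipodal tree. By Lemma \ref{lem_BU} applied to $f\circ\xi$, \emph{for every scheme and every continuous $f:\R^n\to\R^k$, some outcome lies in a fiber of $f$.} It is therefore enough to build schemes whose outcomes all have large neighborhoods. The basic example is a version of Gromov's partition.

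\begin{lemma}
\label{lem_cells}Take a convex body $K\subset\R^n$, a convex function $\varphi$ of class $C^1$ near $K$, and $\varepsilon\in(0,1]$. There exist $h\geq0$ and convex bodies $P(\theta)$, $\theta\in\Theta_h$, with the following properties. Denote by $\nu_\theta$ the probability measure with density proportional to $e^{-\varphi}\mathbf 1_{P(\theta)}$, and by $b(\theta)$ its barycenter.
\begin{itemize}
\item[(i)] The map $b$ is continuous. For each antipodal tree $\T$, the cells $P(\theta)$, $\theta\in\T$, have disjoint interiors and union $K$.
\item[(ii)] For every $\theta$, $\int\langle\nabla\varphi(x)-\nabla\varphi(b(\theta)),x-b(\theta)\rangle\,d\nu_\theta(x)\leq k+\varepsilon$.
\item[(iii)] If $\varphi(x)=|x|^2/2$, then $\nu_\theta\big(|x-b(\theta)|\leq u\sqrt k\big)\geq(u/8)^k$ for every $\theta$ and every $u\in[\varepsilon,1]$.
\end{itemize}
\end{lemma}

\begin{proof}
First take a compactly supported probability measure $\nu$ that has a density $q=e^{-\varphi-U}$, with $U$ convex, on an affine subspace of dimension $j\leq k$. Let $b$ be its barycenter and put $x_\lambda=b+\lambda(x-b)$ for $0<\lambda<1$. By convexity of $U$,
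\[
\lambda^{-j}=\int q(x_\lambda)\,dx\geq\int\exp\big(\varphi(x)-\varphi(x_\lambda)+(1-\lambda)(U(x)-U(b))\big)\,d\nu(x).
\]
Since $\int U\,d\nu\geq U(b)$, Jensen's inequality gives $\int(\varphi(x)-\varphi(x_\lambda))\,d\nu\leq j\log(1/\lambda)$. Divide by $1-\lambda$, let $\lambda\to1$ and use $\int(x-b)\,d\nu=0$ to get
\begin{equation}
\int\langle\nabla\varphi(x)-\nabla\varphi(b),x-b\rangle\,d\nu\leq k. \label{limit1}
\end{equation}
A log-concave density on $\R^j$ satisfies $q(b)\geq e^{-j}\sup q$ (\cite{Fradelizi}). Hence $q(x_\lambda)\geq q(b)^{1-\lambda}q(x)^\lambda\geq e^{-k}q(x)$. When $\varphi(x)=|x|^2/2$, inequality (\ref{limit1}) gives $\nu(|x-b|<2\sqrt k)\geq3/4$. Taking $\lambda=u/2$, we obtain
\begin{equation}
\nu\big(|x-b|<u\sqrt k\big)\geq\frac34\left(\frac u{2e}\right)^k>\left(\frac u8\right)^k,\qquad0<u\leq1. \label{limit2}
\end{equation}
Both estimates are trivial if $j=0$. If $k=n$, they prove the lemma with $h=0$.

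Assume now that $k<n$. Let $\pi_1,\pi_2,\dots:\R^n\to\R^{k+1}$ run periodically through all the coordinate projections. Starting from $K$, define
\[
P(\theta_1,\dots,\theta_i)=P(\theta_1,\dots,\theta_{i-1})\cap\{x:\langle\pi_ix,\theta_i\rangle\geq s_i\},
\]
where $s_i$ is the unique level that halves the volume of $\pi_iP(\theta_1,\dots,\theta_{i-1})$. These convex bodies depend continuously on $\theta$, and changing $\theta_i$ into $-\theta_i$ selects the other half. This gives (i) for every $h$.

Suppose that (ii) or (iii) fails for a sequence of cells of depths $h\to\infty$. Along a subsequence, the cells converge to a compact convex set $P$, and their uniform measures converge weakly. The volume of each coordinate projection is halved at least once per period. So all these projections of $P$ have zero volume, and $\dim P\leq k$. The weak limit is a log-concave measure in the sense of Borell, so it has a log-concave density on the affine hull of its support (\cite{Borell}). The measures $\nu_\theta$ therefore converge weakly to a measure $\nu$ of the type considered above, and their barycenters converge. In case (iii) we may also assume that the values of $u$ converge in $[\varepsilon,1]$. This contradicts (\ref{limit1}) or (\ref{limit2}).
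\end{proof}

\section{A weighted isoperimetric inequality\label{sec_weighted}}

For a regular measure $\mu$, let $d_\tau$ be the Riemannian distance on $I(\mu)$ with line element $\langle\tau(y)^{-1}dy,dy\rangle^{1/2}$, where $\tau$ is given by (\ref{kernel}). It is the distance naturally associated with the energy $\E\langle\tau\nabla f,\nabla f\rangle$ of the weighted Poincar\'e inequalities in \cite{Saumard,Fathi}.

\begin{theorem}
\label{th_weighted}Take a random vector $X$ with a regular distribution $\mu$, and a continuous map $f:I(\mu)\to\R^k$. Then some fiber $F$ of $f$ satisfies
\[
\E\left[d_\tau(X,F)^2\right]\leq k.
\]
In particular, if $\tau\leq\sigma^2\mathrm{Id}$, then $\E[d(X,F)^2]\leq k\sigma^2$.
\end{theorem}

No log-concavity of $\mu$ is assumed. The constant is attained by the Gaussian measure and a coordinate projection. If $k=1$ and $\langle\tau\nabla f,\nabla f\rangle\leq1$, the theorem gives $\var f(X)\leq1$, as does the weighted Poincar\'e inequality. The choice of the kernel matters, as the following example shows.

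\begin{remark}
\label{rem_counter}\upshape Let $n\geq2$. By the divergence theorem on spheres, every rotationally invariant measure on the unit ball has the bounded Stein kernel $\tau(x)=(|x|^2\mathrm{Id}-x\otimes x)/(n-1)$. Choose a continuous density $p(|x|)$, positive on the open ball, such that $p(r_j)/\mu(|x|>r_j)\to0$ along some sequence $r_j\uparrow1$. The sets $\{|x|>r_j\}$ show that the Cheeger constant of $\mu$ is zero. So the one-dimensional result of \cite{Saumard} does not extend to arbitrary bounded kernels.
\end{remark}

\begin{proof}[Proof of Theorem \ref{th_weighted}]
For $x,x'\in\Omega$, put $D(x,x')=\langle\nabla\varphi(x)-\nabla\varphi(x'),x-x'\rangle$. This is the energy, in the metric $\tau^{-1}$, of the image under $\nabla\varphi$ of the segment from $x$ to $x'$. Hence $d_\tau(\nabla\varphi(x),\nabla\varphi(x'))^2\leq D(x,x')$. Set $g=f\circ\nabla\varphi$ and $\delta_t(x)=\inf\{D(x,x'):g(x')=t\}$. We look for $t$ such that $\int\delta_te^{-\varphi}\leq k$.

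Apply Lemma \ref{lem_cells} to $K_m=\{\varphi\leq\min\varphi+m\}$ with $\varepsilon=1/m$. By Lemma \ref{lem_BU}, the map $g\circ b$ has a constant value $t_m$ on some antipodal tree. Summing (ii) over the cells of this tree gives
\begin{equation}
\int_{K_m}\delta_{t_m}\,e^{-\varphi}\leq k+1/m. \label{trunc}
\end{equation}
We have $D(x,x')\geq\varphi(x')-\varphi(x)-\langle\nabla\varphi(x),x'-x\rangle$. The right-hand side is strictly convex in $x'$, is minimal at $x$, and blows up at $\partial\Omega$. Therefore, when $x$ stays in a compact subset of $\Omega$ and $D(x,x')$ stays bounded, $x'$ stays in a compact subset of $\Omega$. By (\ref{trunc}), it follows that $(t_m)$ is bounded. It also follows that $\delta_t\leq\liminf\delta_{t_m}$ along any subsequence with $t_m\to t$. Fatou's lemma proves the first assertion. If $\tau\leq\sigma^2\mathrm{Id}$, then $d\leq\sigma d_\tau$, which gives the second.
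\end{proof}

\section{Waist inequalities for log-concave measures\label{sec_waist}}

The kernel (\ref{kernel}) of a log-concave measure is in general unbounded. Moreover, Theorem \ref{th_weighted} says nothing about small neighborhoods of the fiber. We now overcome both limitations.

\subsection{Changing the scale}

The following proposition is the key step. It says that a scheme that is good at the scale $R$ can be refined into a scheme that is good at smaller scales, at the cost one would pay for a subspace of codimension $k$. We set $a=e^{-32}$.

\begin{proposition}
\label{prop_scale}Take a log-concave measure $\mu$, a scheme $\xi$, $R>0$ and $\varepsilon\in(0,1]$. There exists a scheme $\xi'$ with the following property. For each outcome $A'$ of $\xi'$, there is an outcome $A$ of $\xi$ such that
\begin{equation}
\mu(A'_r)\geq\left(\frac{ar}R\right)^k\mu(A_R)\qquad\text{for all }r\in[\varepsilon R,R], \label{scale1}
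\end{equation}
and
\begin{equation}
\mu(A'_{9R})\geq\frac15\,\mu(A_R). \label{scale2}
\end{equation}
\end{proposition}

The proof conditions $\mu$ on a noisy Gaussian observation, as in Eldan's stochastic localization \cite{Eldan}. We partition first the noise and then the conditional measure.

\medskip
\begin{proof}
Put $s=R/\sqrt k$. Let $X\sim\mu$ and $G\sim\gamma$ be independent, and set $Y=X+sG$. The conditional law $\mu_y$ of $X$ given $Y=y$ is proportional to $e^{-|x-y|^2/2s^2}\mu(dx)$. By Caffarelli's contraction theorem \cite{Caffarelli}, the Brenier map $\Phi_y$ from $\gamma$ to $\mu_y$ is $s$-Lipschitz.

The map $(y,g)\mapsto\Phi_y(g)$ is continuous. Indeed, if $y_m\to y$, then $\mu_{y_m}\to\mu_y$ weakly, so the maps $\Phi_{y_m}$ are equi-Lipschitz and locally bounded. Any locally uniform limit is the gradient of a convex function and pushes $\gamma$ to $\mu_y$. By uniqueness, it equals $\Phi_y$.

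Apply Lemma \ref{lem_cells} with $\varphi(x)=|x|^2/2$ and a ball $K$ such that $\gamma(K)\geq9/10$. Then $\nu_\theta$ is $\gamma$ conditioned on $P(\theta)$, and (ii) gives
\begin{equation}
\int|g-b(\theta)|^2\,d\nu_\theta(g)\leq2k. \label{second}
\end{equation}
Define
\[
\xi'(\theta,\eta,\zeta)=\Phi_{\xi(\theta)+sb(\eta)}\big(b(\zeta)\big).
\]
An antipodal tree for $\xi'$ consists of a tree $\T$ for $\xi$, a tree $\T_\theta$ for each $\theta\in\T$, and a tree $\T_{\theta,\eta}$ for each $\theta\in\T$ and $\eta\in\T_\theta$. Fix these trees and let $A'$ be the corresponding outcome. Put
\[
A=\xi(\T),\qquad Z=\{\xi(\theta)+sb(\eta):\theta\in\T,\ \eta\in\T_\theta\}.
\]

\emph{Step 1: $Y$ is often close to $Z$.} Take $x\in A_R$ and choose $\theta\in\T$ with $|x-\xi(\theta)|\leq R$. By (\ref{second}) and Markov's inequality in each cell, $G$ lies within $2\sqrt k$ of $b(\T_\theta)$ with probability at least $\frac9{10}\cdot\frac12\geq\frac25$. In that case $x+sG\in Z_{3R}$. Hence
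\begin{equation}
\mathbb P(Y\in Z_{3R})\geq\frac25\,\mu(A_R). \label{step1}
\end{equation}

\emph{Step 2: if $y$ is close to $Z$, then $\mu_y$ charges the neighborhoods of $A'$.} Take $y\in Z_{3R}$ and $z=\xi(\theta)+sb(\eta)\in Z$ with $|y-z|\leq3R$. The density $d\mu_y/d\mu_z$ is proportional to $e^{\langle v,x\rangle}$, where $v=(y-z)/s^2$. The function
\[
\ell(g)=\langle v,\Phi_z(g)\rangle-\int\langle v,\Phi_z\rangle\,d\gamma
\]
is centered and Lipschitz with constant $s|v|\leq3\sqrt k$. By the Gaussian concentration and Poincar\'e inequalities, $\int e^\ell d\gamma\leq e^{9k/2}$ and $\int|\ell|\,d\gamma\leq3\sqrt k$. In particular,
\begin{equation}
\mu_y(A'_r)\geq e^{-9k/2}\int\mathbf 1_{A'_r}(\Phi_z(g))\,e^{\ell(g)}\,d\gamma(g). \label{tilt}
\end{equation}
Using (\ref{second}) again,
\[
\sum_{\zeta\in\T_{\theta,\eta}}\gamma(P(\zeta))\,|\ell(b(\zeta))|\leq3\sqrt k+3\sqrt k\sqrt{2k}\leq8k.
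\]
So the cells of $\T_{\theta,\eta}$ with $|\ell(b(\zeta))|\leq20k$ have total Gaussian measure at least $\frac9{10}-\frac25=\frac12$.

Let $u=r/R\in[\varepsilon,1]$. In such a cell, consider the points $g$ with $|g-b(\zeta)|\leq u\sqrt k$. By Lemma \ref{lem_cells}(iii), they carry a proportion at least $(u/8)^k$ of the measure of the cell. They satisfy $\ell(g)\geq-23k$. Moreover, $\Phi_z(g)$ lies within $su\sqrt k=r$ of the point $\Phi_z(b(\zeta))\in A'$. Thus (\ref{tilt}) gives
\begin{equation}
\mu_y(A'_r)\geq\frac12\,e^{-28k}\left(\frac r{8R}\right)^k. \label{step2}
\end{equation}

\emph{Step 3: conclusion.} We have $\mu(A'_r)=\E[\mu_Y(A'_r)]$ and $40\leq e^4$. So (\ref{step1}) and (\ref{step2}) imply (\ref{scale1}).

For $y\in Z_{3R}$, inequality (\ref{step2}) with $r=R$ shows that the $s$-Lipschitz function $g\mapsto d(\Phi_y(g),A')$ is at most $R$ on a set of Gaussian measure at least $e^{-31k}$. By Gaussian concentration, its median is at most $R+s\sqrt{62k}\leq9R$. Hence $\mu_y(A'_{9R})\geq1/2$, and (\ref{step1}) gives (\ref{scale2}).
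\end{proof}

\begin{corollary}
\label{cor_fiber}Take a log-concave measure $\mu$. Assume that there is a scheme whose outcomes $A$ all satisfy $\mu(A_R)\geq m>0$. Then every continuous $f:\R^n\to\R^k$ has a fiber $F$ such that
\[
\mu(F_{9R})\geq m/5\qquad\text{and}\qquad\mu(F_r)\geq m\,(ar/R)^k\quad\text{for all }r\in(0,R].
\]
\end{corollary}

\begin{proof}
Apply Proposition \ref{prop_scale} with $\varepsilon=1/j$, and then Lemma \ref{lem_BU}. This gives a fiber $F^j=f^{-1}(t_j)$ that satisfies the first inequality, and the second one for $r\in[R/j,R]$. By the first inequality, all the $F^j$ meet a fixed ball. So $(t_j)$ is bounded, and we may assume that $t_j\to t$. Put $F=f^{-1}(t)$. By continuity of $f$, a point that belongs to infinitely many of the sets $(F^j)_r$ belongs to $F_r$. Hence $\mu(F_r)\geq\limsup_j\mu((F^j)_r)$ for every $r>0$.
\end{proof}

\subsection{From concentration to waists}

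\begin{theorem}
\label{th_conc}Take a log-concave measure $\mu$ on $\R^n$. Assume that $R>0$ is such that, for every closed set $A$,
\begin{equation}
\mu(A)\geq e^{-35k}\quad\Longrightarrow\quad\mu(A_R)\geq1/2. \label{conc}
\end{equation}
Then there is a scheme whose outcomes $A$ all satisfy $\mu(A_{2R})\geq1/2$. Furthermore, every continuous $f:\R^n\to\R^k$ has a fiber $F$ such that
\[
\mu(F_{2R})\geq\frac12\qquad\text{and}\qquad\mu(F_r)\geq\frac12\left(\frac{ar}{2R}\right)^k\quad\text{for all }r\in(0,2R].
\]
\end{theorem}

Assumption (\ref{conc}) involves only distance functions, which are real-valued and Lipschitz. The conclusion holds for vector-valued maps with no regularity beyond continuity.

\medskip
\begin{proof}
Say that $L$ is \emph{admissible} if some scheme has $\mu(A_L)\geq1/2$ for all its outcomes $A$. The constant scheme $\xi=0$ shows that every large enough $L$ is admissible.

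Suppose that $L\geq4R$ is admissible. Proposition \ref{prop_scale}, applied at the scale $L$ with $\varepsilon=1/4$, gives a scheme whose outcomes satisfy
\[
\mu(A'_{L/4})\geq\tfrac12(a/4)^k\geq e^{-35k}.
\]
By (\ref{conc}), $\mu(A'_{L/4+R})\geq1/2$. Since $L/4+R\leq L/2$, the radius $L/2$ is admissible. Starting from $L=2^jR$ with $j$ large, we reach $2R$ in finitely many steps.

Corollary \ref{cor_fiber} now provides a fiber with the stated bound on $\mu(F_r)$. For $r=R/2$ this bound is at least $e^{-35k}$, so (\ref{conc}) gives $\mu(F_{2R})\geq1/2$.
\end{proof}

\subsection{Bounded Stein kernels}

We say that $X$ is $\sigma$-sub-Gaussian if $\E e^{\langle\theta,X-\E X\rangle}\leq e^{\sigma^2|\theta|^2/2}$ for all $\theta\in\R^n$. The main theorem of \cite{OAI} states that the law $\mu$ of a log-concave $\sigma$-sub-Gaussian vector satisfies
\begin{equation}
\ent_\mu(g^2)\leq C\sigma^2\int|\nabla g|^2d\mu \label{LSI}
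\end{equation}
for all smooth compactly supported $g$. By Herbst's argument (\cite{Ledoux}), such a measure satisfies (\ref{conc}) with $R=C\sigma\sqrt k$.

\begin{theorem}
\label{th_subgauss}Take a log-concave measure $\mu$ on $\R^n$. Assume that $\mu$ is centered and has a Stein kernel with $\|\tau\|_{op}\leq\sigma^2$, or more generally that $\mu$ is $\sigma$-sub-Gaussian. Then every continuous $f:\R^n\to\R^k$ has a fiber $F$ such that
\[
\mu\big(F_{C\sigma\sqrt k}\big)\geq\frac12\qquad\text{and}\qquad\mu(F_r)\geq\left(\frac{cr}{\sigma\sqrt k}\right)^k\quad\text{for all }r\in(0,\sigma\sqrt k].
\]
\end{theorem}

The Gaussian measure shows that the dependence on $k$, $r$ and $\sigma$ is optimal. In contrast with Remark \ref{rem_counter}, any bounded Stein kernel will do.

\medskip
\begin{proof}
Let $u$ be a unit vector. Taking $\phi(x)=\psi(\langle x,u\rangle)u$ in (\ref{stein}) shows that the Stein kernel of $\langle X,u\rangle$ is the conditional expectation of $\langle\tau(X)u,u\rangle$ given $\langle X,u\rangle$. It is therefore at most $\sigma^2$. The one-dimensional Laplace bound of \cite{Saumard}, Section 4, then shows that $X$ is $\sigma$-sub-Gaussian. It remains to apply Theorem \ref{th_conc} with $R=C\sigma\sqrt k$.
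\end{proof}

\subsection{Isotropic measures}

We come to the main result. Recall that $\Lambda=\min\{k,\log(en),n/k\}$.

\begin{theorem}
\label{th_main}Take an isotropic log-concave measure $\mu$ on $\R^n$ and a continuous map $f:\R^n\to\R^k$. Then some fiber $F$ of $f$ satisfies
\[
\mu\big(F_{C\sqrt{k\Lambda}}\big)\geq\frac12\qquad\text{and}\qquad\mu(F_r)\geq\left(\frac{cr}{\sqrt{k\Lambda}}\right)^k\quad\text{for all }r\in(0,\sqrt{k\Lambda}].
\]
\end{theorem}

Since $\Lambda\leq k$, the bounds do not depend on $n$. For a coordinate projection, the slicing theorem (recalled in Section \ref{sec_bodies}) gives $\mu(F_r)\leq(Cr/\sqrt k)^k$ for every fiber. So the theorem is sharp up to the factor $\Lambda$, and it is of optimal order when $k$ or $n/k$ is bounded. Theorem \ref{th_conc} cannot remove $\Lambda$ by itself, since (\ref{conc}) requires $R\geq ck$ for a product of exponential measures.

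We use two further results. The first is the KLS theorem (\cite{BKL,BK}): every isotropic log-concave measure satisfies
\begin{equation}
\var_\mu(g)\leq C\int|\nabla g|^2d\mu \label{KLS}
\end{equation}
for locally Lipschitz $g\in L_2(\mu)$. It implies exponential concentration (\cite{Ledoux}), so that for $p\geq1$,
\begin{equation}
\mu(A)\geq e^{-p}\quad\Longrightarrow\quad\mu(A_{Cp})\geq1/2. \label{expconc}
\end{equation}
The second is a theorem of Eldan and Lehec \cite{EL}. For any isotropic log-concave $X$ in $\R^n$ and any seminorm,
\begin{equation}
\E\|X\|\leq C\kappa_n\sqrt{\log(en)}\ \E\|G\|,\qquad G\sim\gamma. \label{EL}
\end{equation}
Here $\kappa_n$ is the supremum of $\|\E[\langle X,u\rangle X\otimes X]\|_{HS}$ over such vectors $X$ and unit vectors $u$. We have $\kappa_n\leq C$. Indeed, for $M=\E[\langle X,u\rangle X\otimes X]$, the Cauchy--Schwarz inequality and (\ref{KLS}) give
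\[
\|M\|_{HS}^2=\E[\langle X,u\rangle\langle MX,X\rangle]\leq\var(\langle MX,X\rangle)^{1/2}\leq C\|M\|_{HS}.
\]

The bound $\Lambda\leq\log(en)$ comes from the next lemma, where $H$ denotes the relative entropy.

\begin{lemma}
\label{lem_core}For every isotropic log-concave measure $\mu$ on $\R^n$, there is a log-concave measure $\nu$ that is $C\sqrt{\log(en)}$-sub-Gaussian and satisfies $H(\nu|\mu)\leq\log2$.
\end{lemma}

\begin{proof}
Let $\sigma=C_1\sqrt{\log(en)}$, where $C_1$ is a large universal constant. Take a dense sequence $(\theta_j)$ in $\R^n$ and put $\beta_j=e^{\sigma^2|\theta_j|^2/2}$. For $m\in\R_+^N$, set
\[
U_m(x)=\sum_{j\leq N}m_j\cosh\langle\theta_j,x\rangle,\qquad\beta(m)=\E[U_m(\sigma G)]=\sum_{j\leq N}m_j\beta_j.
\]
The set $K=\{U_m\leq2\beta(m)\}$ is convex and symmetric, and $\mathbb P(\sigma G\in K)\geq1/2$. So the gauge $\|G\|_K$ has median at most $1/\sigma$, and hence mean at most $C/\sigma$. If $C_1$ is large enough, (\ref{EL}) gives $\E\|X\|_K\leq1/2$, and so $\mu(K)\geq1/2$. Consequently,
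\[
\Psi(m):=-\log\int e^{-U_m}d\mu-3\beta(m)\leq\log2-\beta(m).
\]
The continuous function $\Psi$ therefore attains its maximum on $\R_+^N$ at some point $m$.

Let $\nu_N$ be the log-concave measure proportional to $e^{-U_m}\mu$. The first-order conditions read $\int\cosh\langle\theta_j,x\rangle\,d\nu_N\leq3\beta_j$ for $j\leq N$, with equality when $m_j>0$. Hence $\int U_m\,d\nu_N=3\beta(m)$, and $H(\nu_N|\mu)=\Psi(m)\leq\log2$.

This entropy bound makes $(\nu_N)$ tight. Any weak limit $\nu$ satisfies $H(\nu|\mu)\leq\log2$, so it has a density, which is log-concave. By Fatou's lemma and the density of $(\theta_j)$, we have $\int\cosh\langle\theta,x\rangle\,d\nu\leq3e^{\sigma^2|\theta|^2/2}$ for all $\theta$. Thus $\nu(|\langle x,u\rangle|\geq t)\leq6e^{-t^2/2\sigma^2}$ for every unit vector $u$, and $\nu$ is $C\sigma$-sub-Gaussian.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_main}]
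We claim that there is a scheme whose outcomes all satisfy $\mu(A_R)\geq1/16$, with $R=C\sqrt{k\Lambda}$ and $C\geq1$. We treat the three terms of $\Lambda$ in turn.

If $\Lambda=k$, then (\ref{expconc}) shows that (\ref{conc}) holds with the radius $Ck$. The claim follows from Theorem \ref{th_conc}.

If $\Lambda=\log(en)$, take the measure $\nu$ of Lemma \ref{lem_core}. By (\ref{LSI}) and Theorem \ref{th_conc}, there is a scheme whose outcomes satisfy $\nu(A_R)\geq1/2$, with $R=C\sqrt{k\log(en)}$. For any Borel set $E$,
\[
\nu(E)\log\frac1{\mu(E)}\leq H(\nu|\mu)+\log2\leq2\log2.
\]
Hence $\mu(A_R)\geq1/16$.

If $\Lambda=n/k$, the constant scheme $\xi=0$ works, since $\mu(|x|\leq2\sqrt n)\geq3/4$.

We now apply Corollary \ref{cor_fiber} to $\mu$. It gives a fiber with $\mu(F_r)\geq\frac1{16}(ar/R)^k$ for $0<r\leq R$, and with $\mu(F_{9R})\geq1/80$. By (\ref{expconc}), $\mu(F_{9R+C})\geq1/2$. Since $k\Lambda\geq1$, the proof is complete.
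\end{proof}

\section{Convex bodies\label{sec_bodies}}

As in \cite{Klartag}, we measure a fiber by its lower Minkowski content,
\[
\vol^*_{n-k}(F)=\liminf_{\varepsilon\to0}\frac{\vol_n(F_\varepsilon)}{\omega_k\varepsilon^k},
\]
where $\omega_k$ is the volume of the unit ball of $\R^k$. For flat sections and compact smooth submanifolds of codimension $k$, it is the usual volume. We also use the slicing theorem of Klartag and Lehec \cite{KL}: a log-concave density on $\R^k$ with covariance matrix $\Sigma$ is bounded by $C^k(\det\Sigma)^{-1/2}$.

\begin{corollary}
\label{cor_bodies}Take a convex body $K\subset\R^n$. Let $E$ be spanned by $k$ orthonormal eigenvectors of its covariance matrix, associated with the $k$ largest eigenvalues. Then, for every continuous $f:K\to\R^k$,
\[
\sup_{t\in\R^k}\vol^*_{n-k}\big(f^{-1}(t)\big)\ \geq\ \left(\frac c{\sqrt\Lambda}\right)^k\ \sup_{x\in E}\vol_{n-k}\big(K\cap(x+E^\perp)\big).
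\]
\end{corollary}

The supremum on the right is the value of the left-hand side for the orthogonal projection onto $E$. So, among all continuous maps, this projection minimizes the size of the largest fiber up to a factor depending only on $k$. This is the KLS statement in codimension $k$.

If $K$ has volume one and its covariance matrix is a multiple of the identity, the proof below shows that some fiber has volume at least $(c/\sqrt\Lambda)^k$. The bound $c^{n-k}$ of \cite{Klartag} is much smaller when $k=o(n)$. It is of the same form when $k$ is proportional to $n$, and it remains better when $n-k=o(n)$.

\medskip
\begin{proof}
Assume that $K$ is centered, with covariance matrix $\Sigma$ and eigenvalues $\lambda_1\geq\dots\geq\lambda_n$. The uniform measure on $K'=\Sigma^{-1/2}K$ is isotropic. Let $\pi$ be the nearest point projection onto $K'$, and apply Theorem \ref{th_main} to $f\circ\Sigma^{1/2}\circ\pi$. This gives a fiber $\widetilde F$. Since $\pi$ is a contraction that fixes $K'$, we have $K'\cap\widetilde F_r\subset(\pi\widetilde F)_r$.

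Let $B$ be the unit ball and put $\mathcal E=\Sigma^{1/2}B$. The set $F=\Sigma^{1/2}\pi\widetilde F$ is a fiber of $f$, and for small $r$,
\[
\vol_n(F+r\mathcal E)\geq\vol_n(K)\left(\frac{cr}{\sqrt{k\Lambda}}\right)^k.
\]
We have $\mathcal E\subset(\mathcal E\cap E)+\sqrt{\lambda_k}B$. By a volume argument in $E$, the ellipsoid $\mathcal E\cap E$ is covered by $N\leq3^k\prod_{j\leq k}(\lambda_j/\lambda_k)^{1/2}$ balls of radius $\sqrt{\lambda_k}$. Therefore $\vol_n(F+r\mathcal E)\leq N\vol_n(F_\varepsilon)$, with $\varepsilon=2r\sqrt{\lambda_k}$. Since $\omega_k\leq(C/\sqrt k)^k$, letting $r\to0$ gives
\[
\vol^*_{n-k}(F)\geq\left(\frac c{\sqrt\Lambda}\right)^k\frac{\vol_n(K)}{\sqrt{\lambda_1\cdots\lambda_k}}.
\]
Finally, $x\mapsto\vol_{n-k}(K\cap(x+E^\perp))/\vol_n(K)$ is a log-concave density on $E$, whose covariance matrix has eigenvalues $\lambda_1,\dots,\lambda_k$. By the slicing theorem, it is at most $C^k(\lambda_1\cdots\lambda_k)^{-1/2}$. Combining the two bounds proves the corollary.
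\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} A. Akopyan and R. Karasev. Gromov's waist of non-radial Gaussian measures and radial non-Gaussian measures. In \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 2256, Springer, 2020.

\bibitem{BK} K. Balasubramanian and S. Kasiviswanathan. A dimension-free bound on the Poincar\'e constant of isotropic log-concave measures. arXiv:2610.07728, 2026.

\bibitem{BKL} P. Bizeul, B. Klartag and J. Lehec. Presenting a proof of the Kannan--Lov\'asz--Simonovits conjecture. arXiv:2610.05474, 2026.

\bibitem{Borell} C. Borell. Convex measures on locally convex spaces. \emph{Ark. Mat.} 12, 1974.

\bibitem{Caffarelli} L. A. Caffarelli. Monotonicity properties of optimal transportation and the FKG and related inequalities. \emph{Comm. Math. Phys.} 214, 2000.

\bibitem{CEK} D. Cordero-Erausquin and B. Klartag. Moment measures. \emph{J. Funct. Anal.} 268, 2015.

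\bibitem{CFP} T. A. Courtade, M. Fathi and A. Pananjady. Existence of Stein kernels under a spectral gap, and discrepancy bounds. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 55, 2019.

\bibitem{Eldan} R. Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geom. Funct. Anal.} 23, 2013.

\bibitem{EL} R. Eldan and J. Lehec. Bounding the norm of a log-concave vector via thin-shell estimates. In \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 2116, Springer, 2014.

\bibitem{Fathi} M. Fathi. Stein kernels and moment maps. \emph{Ann. Probab.} 47, 2019.

\bibitem{Fradelizi} M. Fradelizi. Sections of convex bodies through their centroid. \emph{Arch. Math.} 69, 1997.

\bibitem{Gromov} M. Gromov. Isoperimetry of waists and concentration of maps. \emph{Geom. Funct. Anal.} 13, 2003.

\bibitem{KLS} R. Kannan, L. Lov\'asz and M. Simonovits. Isoperimetric problems for convex bodies and a localization lemma. \emph{Discrete Comput. Geom.} 13, 1995.

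\bibitem{Klartag} B. Klartag. Convex geometry and waist inequalities. \emph{Geom. Funct. Anal.} 27, 2017.

\bibitem{KL} B. Klartag and J. Lehec. Affirmative resolution of Bourgain's slicing problem using Guan's bound. \emph{Geom. Funct. Anal.} 35, 2025.

\bibitem{Ledoux} M. Ledoux. \emph{The Concentration of Measure Phenomenon}. American Mathematical Society, 2001.

\bibitem{LNP} M. Ledoux, I. Nourdin and G. Peccati. Stein's method, logarithmic Sobolev and transport inequalities. \emph{Geom. Funct. Anal.} 25, 2015.

\bibitem{Memarian} Y. Memarian. On Gromov's waist of the sphere theorem. \emph{J. Topol. Anal.} 3, 2011.

\bibitem{Milman} E. Milman. On the role of convexity in isoperimetry, spectral gap and concentration. \emph{Invent. Math.} 177, 2009.

\bibitem{OAI} OpenAI. A dimension-free logarithmic Sobolev inequality for subgaussian log-concave measures. Preprint, github.com/openai/math, September 2026.

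\bibitem{Saumard} A. Saumard. Weighted Poincar\'e inequalities, concentration inequalities and tail bounds related to Stein kernels in dimension one. arXiv:1804.03926, 2018.

\end{thebibliography}

\end{document}
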